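\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nn}[1]{[\![#1]\!]}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Anisotropic Hyperbolic Systems]
{Global Existence for Anisotropic Hyperbolic Systems and Elastic Waves in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Small localized data are shown to give global solutions of quasilinear
symmetric hyperbolic systems in three space dimensions under the null
condition, with no rotational symmetry. The slowness sheets must be convex
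and curved. They need not be quadrics, and they may cross or touch, subject to
a nondegeneracy condition. This gives global nonlinear elastic waves in weakly
anisotropic transversely isotropic solids, and for an open set of elasticity
tensors with no symmetry.
\end{abstract}

\maketitle

\section{Introduction}

We study small solutions of symmetrizable hyperbolic systems
\begin{equation}
\label{pde}
\partial_tU+A^i(U)\partial_iU=B(U),\qquad U:\rr^{1+3}\to\rr^d,
\end{equation}
where $A^i$ and $B$ are smooth near the origin and $B(U)=O(|U|^2)$. The speed of a
wave is allowed to depend both on its polarization and on its direction.
Under a null condition and geometric hypotheses on the linear part, we
show that solutions are global, decay like $1/t$, and scatter. The main
example is the motion of an anisotropic hyperelastic solid.

For such systems the rotations, like the Lorentz boosts, fail to commute
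with the linear operator. Only the translations and the scaling field remain.
The scaling field forces the solution to be a superposition of plane waves
whose fronts pass near the space-time origin. If the slowness sheets are
curved, a bound for the amplitudes of these waves gives the
decay rate $1/t$ without any angular regularity. The amplitudes are in turn
bounded by integrals of $|U|^2$ over hyperplanes, which we can control up to
logarithms. The central step, in Section \ref{bil}, is to gain a power of $t$
when one of two interacting waves was produced at a much earlier time.

For a single speed, global existence under the null condition is due to
Christodoulou \cite{Ch} and Klainerman \cite{Kl}. Several isotropic speeds were
treated by Yokoyama \cite{Yo} and by Sideris and Tu \cite{ST}, whose paper is our
starting point. In isotropic elasticity small solutions exist almost
globally \cite{J3}, \cite{KS}, may blow up \cite{J2}, and are global
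under the null condition \cite{S1}, \cite{S2}, \cite{Ag}. These existence
proofs depend on the rotations.

Without isotropy, linear decay has been studied for crystal optics
\cite{Li} and for hexagonal elastic media \cite{Sto}, and Liess \cite{Li2} obtained
global solutions in crystal optics for nonlinearities of higher order. The closest
work is that of Anderson \cite{An} on cubic systems in 2D, of Wang \cite{W} on
quadratic systems in 3D whose speeds agree in one direction, and of
Klainerman and Wang \cite{KW}, who derive decay from the scaling field alone and apply it to
cubic equations. These three papers concern diagonal systems of wave
equations, whose cones are quadrics. We know of no earlier global result for the
quadratically nonlinear equations of anisotropic elasticity.

Several of our tools have well known sources. Plane wave expansions are
classical \cite{J1}, and the use of scaling in place of missing symmetries goes back to
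\cite{KS}. Pointwise bounds in frequency are familiar from the method of space-time
resonances \cite{GMS}, \cite{PS}. Lemma \ref{conv} is a relative of the
estimates for convolutions of cones in \cite{KM}.

Our hypotheses exclude conical and parabolic points of the slowness surface,
which generally produce linear decay slower than $1/t$. In particular, biaxial
optical crystals and typical cubic elastic crystals are not covered.

The results are stated in Section \ref{main}. Sections
\ref{comm}--\ref{bil} contain the algebraic, geometric, linear, and bilinear
estimates, and Section \ref{energy} assembles them.

\section{Notation}

We write $X=(t,x)$ for points, $\Xi=(\tau,\xi)$ for frequencies, and
$\zeta=(\zeta_0,\zeta')$ for unit vectors in $\rr^4$. The spatial Fourier
transform is $\hat g$, and the space-time transform is
$\widetilde G(\Xi)=\int e^{-iX\cdot\Xi}G\,dX$. Repeated indices $i$ are summed
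from 1 to 3. Our vector fields are
\[
\Gamma=(\partial_t,\nabla,S),\qquad S=t\partial_t+x\cdot\nabla .
\]
A product of $|a|$ of them is denoted by $\Gamma^a$, and
$|u|_k=\sum_{|a|\le k}|\Gamma^au|$.

Put $A(\xi)=A^i(0)\xi_i$ and $P(\Xi)=\tau+A(\xi)$. With
$L=\partial_t+A^i(0)\partial_i$, the system reads
\[
LU=\cN(U)\equiv-(A^i(U)-A^i(0))\partial_iU+B(U).
\]
The orthogonal projection onto $\ker A(\xi)$ is $\Pi_0(\xi)$, and $D=-i\nabla$.

Fix a smooth even function $0\le\chi\le1$ that equals 1 on $[-1,1]$ and is supported in
$[-2,2]$. The letters $T,T'$ denote numbers in $\{1,2,4,\ldots\}$, and $\ell=\log(2+T)$.
A \emph{cutoff of scale} $T$ is a function $\phi(t)$ supported in $[T,4T]$ with
$|\partial_t^k\phi|\le C_kT^{-k}$. Fluxes through slabs are measured by
\[
\|u\|_\zeta^2=\sup_{y\in\rr}\int_{|X\cdot\zeta-y|\le1}|u|^2dX,\qquad
\cX_T(u)=\sup_{|\zeta|=1}\|\mathbf 1_{T\le t\le4T}\,u\|_\zeta .
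\]
In frequency we use the weight
\[
w(\Xi)=|\Xi|^{5/4}\la\Xi\ra^3,\qquad \la\Xi\ra=(1+|\Xi|^2)^{1/2}.
\]
Constants in $\lesssim$ and $O(\cdot)$ may depend on the system and on the
number of derivatives involved.

\section{Main Result}
\label{main}

We make three assumptions on the structure of \eqref{pde}.

\medskip
\noindent\textbf{(H1)} There is a smooth symmetric matrix $A^0(U)$, with
$A^0(0)=I$, such that each $A^0A^i$ is symmetric. Moreover,
$\Pi_0(D)\cN(U)=0$ for all small $U\in C_0^\infty(\rr^3)$.

\medskip
The second part says that modes of speed zero are not excited. It is vacuous if
$A(\xi)$ is invertible for $\xi\ne0$.

\medskip
\noindent\textbf{(H2)} Outside finitely many \emph{exceptional} lines through
the origin, the positive part of $A(\xi)$ is
$\sum_{j=1}^m\lambda_j(\xi)\Pi_j(\xi)$. Here the $\Pi_j$ are smooth, mutually
orthogonal projections, homogeneous of degree 0, and the $\lambda_j$ are distinct
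smooth functions, homogeneous of degree 1. For $|\omega|=1$, the number
$\lambda_j(\omega)$ and the eigenvalues of $\nabla^2\lambda_j(\omega)$ on
$\omega^\perp$ lie between two positive constants.

\medskip
The values of different $\lambda_j$ may coincide at some points. Each
$\lambda_j$ extends to a convex function of class $C^{1,1}$ on
$\rr^3\setminus0$. Its \emph{slowness sheet} is $\{\lambda_j=1\}$, and its
\emph{wave surface} is $\Sigma_j=\nabla\lambda_j(\mathbb S^2)$. The negative part of
$A(\xi)$ is described by $\lambda_{-j}(\xi)=-\lambda_j(-\xi)$ and
$\Pi_{-j}(\xi)=\Pi_j(-\xi)$, and we put $\Sigma_{-j}=\Sigma_j$.

\medskip
\noindent\textbf{(H3)} For $1\le j<k\le m$, each tangent plane of each wave surface
$\Sigma_l$ meets $\Sigma_j\cap\Sigma_k$ in a finite set.

\medskip
This is automatic when $l$ is $j$ or $k$. Hence it holds if $m\le2$. It also holds if the
wave surfaces are disjoint.

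The quadratic part of $\cN(U)$ has the two symbols
\[
q_0(\xi;Y,Y')=B''(0)(Y,Y'),\qquad
q_1(\xi;Y,Y')=(Y\cdot\nabla_UA^i)(0)\,\xi_iY'.
\]
The \emph{null condition} is that, for every $\xi\ne0$ and $\lambda\ne0$,
\begin{equation}
\label{nc}
Z\cdot q_0(\xi;Y,Y')=Z\cdot q_1(\xi;Y,Y')=0
\quad\mbox{for } Y,Y',Z\in\ker(A(\xi)-\lambda).
\end{equation}
At a simple eigenvalue, the condition on $q_1$ is linear degeneracy at the single state
$U=0$. Nothing is assumed about interactions between different eigenspaces.

\begin{theorem}
\label{thm}
Assume {\rm (H1)--(H3)} and \eqref{nc}. There are an integer $n$ and constants
$\eps_0,\gamma,C>0$ with the following property. If $\Pi_0(D)U(0)=0$ and
\[
\sum_{k\le2n}\|\la x\ra^{2n+2}\nabla^kU(0)\|_{L^2}\le\eps\le\eps_0,
\]
then \eqref{pde} has a unique solution $U\in C([0,\infty);H^{2n})$, and
\[
|U(t,x)|_n\le C\eps\la t\ra^{-1},\qquad
\big\||U(t)|_{2n}\big\|_{L^2}\le C\eps\la t\ra^{C\eps}.
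\]
Furthermore, there is a solution of $LU_+=0$ with
$\|U(t)-U_+(t)\|_{L^2}\le C\eps\la t\ra^{-\gamma/2}$.
\end{theorem}

\begin{remark}
When the systems of \cite{ST} are written in first order form, the
$\Sigma_j$ are concentric spheres and \eqref{nc} is the null condition of that
paper, including its version for repeated speeds. The data in \cite{ST} are allowed to be
rougher and to decay more slowly than ours.
\end{remark}

We turn to elasticity. The displacement of a homogeneous hyperelastic solid with unit
density solves
\begin{equation}
\label{el}
\partial_t^2u=\operatorname{div}W'(\nabla u).
\end{equation}
By frame indifference, the stored energy $W(G)$ is a function of the strain
$E=\frac12(G+G^{\mathsf T}+G^{\mathsf T}G)$. We assume that it is smooth and that
$W=\frac12\mathsf C(E,E)+O(|E|^3)$, where the elasticity tensor $\mathsf C$ is positive
definite on symmetric matrices and ignores antisymmetric parts. The acoustic tensor is the
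symmetric matrix defined by
$e\cdot\cA(\xi)e=\mathsf C(e\otimes\xi,e\otimes\xi)$. We call $\mathsf C$
\emph{admissible} if $\cA(\xi)^{1/2}$ has a spectral decomposition satisfying
(H2) and (H3). If $W_3(G)$ denotes the cubic part of $W$, the null condition becomes
\begin{equation}
\label{enc}
W_3(e\otimes\xi)=0\quad\mbox{whenever $e$ is an eigenvector of $\cA(\xi)$}.
\end{equation}

\begin{theorem}
\label{thm2}
{\rm (a)} If $\mathsf C$ is admissible and \eqref{enc} holds, then the conclusions
of Theorem \ref{thm} hold for \eqref{el}, with $U=(\partial_tu,\nabla u)$ and
no constraint on the data other than smallness.

{\rm (b)} Every transversely isotropic tensor sufficiently close to an isotropic one is
admissible. So is every tensor in a nonempty open subset of the 21-dimensional space of all elasticity
tensors.

{\rm (c)} For every $\mathsf C$, condition \eqref{enc} is satisfied by the
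stored energies
\[
W=\tfrac12(1-\tr E)\,\mathsf C(E,E)+O(|E|^4).
\]
\end{theorem}

\begin{proof}
(a) Add the null Lagrangian $s[(\tr G)^2-\tr G^2]$ to $W$. This changes neither
\eqref{el} nor $\cA$ nor $W_3$, and it makes $W''(0)$ positive definite on all matrices if $s>0$ is
small. For $U=(p,G)$, the system
\[
\partial_tp_a=W''_{ai,bk}(G)\,\partial_iG_{bk},\qquad \partial_tG=\nabla p
\]
has the symmetrizer $\operatorname{Diag}(I,W''(G))$. A constant change of the
variable $G$ normalizes it at the origin.

The range of $A(\xi)$ consists of the pairs $(p,e\otimes\xi)$. It contains the Fourier
transforms of the data and of the nonlinearity, which has only $p$-components. The eigenvectors with
eigenvalue $\lambda\ne0$ are $(-\lambda e,e\otimes\xi)$, where
$\cA(\xi)e=\lambda^2e$. This gives (H1)--(H3). On such eigenvectors, the trilinear form in \eqref{nc}
is a multiple of $W'''(0)(e\otimes\xi,e'\otimes\xi,e''\otimes\xi)$.
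It vanishes by \eqref{enc} and polarization.

(b) Take the third axis as the axis of symmetry, let $\rho^2=\xi_1^2+\xi_2^2$, and use
Voigt's notation. The azimuthal direction is an eigenvector of $\cA(\xi)$ with eigenvalue
$c_{66}\rho^2+c_{44}\xi_3^2$. On the meridian plane, $\cA(\xi)$ is
\[
\begin{pmatrix}c_{11}\rho^2+c_{44}\xi_3^2&(c_{13}+c_{44})\rho\xi_3\\
(c_{13}+c_{44})\rho\xi_3&c_{44}\rho^2+c_{33}\xi_3^2\end{pmatrix}.
\]
The trace and determinant of this matrix are polynomials in $\xi$. Near an isotropic
tensor its two eigenvalues are therefore distinct, smooth, and $C^2$-close on $\mathbb S^2$ to
constants. The three projections are smooth off the axis, and we merge the two
shear modes if they coincide identically. Thus (H2) holds. The fastest wave
surface strictly encloses the others, so its tangent planes miss them, and (H3) follows.

For the open set we use an example of the type found in \cite{AL}. The
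orthotropic tensor with
\[
(c_{11},c_{22},c_{33},c_{44},c_{55},c_{66})=(5,2,300,4,6,3),\quad
(c_{12},c_{13},c_{23})=(-3,-6,-4)
\]
is positive definite. Its acoustic tensor is diagonal, with entries
\[
3\xi_1^2+2\xi_2^2+4\xi_3^2<5\xi_1^2+3\xi_2^2+6\xi_3^2<6\xi_1^2+4\xi_2^2+300\xi_3^2
\]
in increasing order. Simple eigenvalues, positive curvature, and nested wave surfaces all persist under
perturbation.

(c) Let $G=e\otimes\xi$ with $\cA(\xi)e=\lambda^2e$. Then
$G^{\mathsf T}G=|e|^2\xi\otimes\xi$ and $\mathsf C(G,\xi\otimes\xi)=\xi\cdot\cA(\xi)e$, so
\[
2W_3(G)=\mathsf C(G,G^{\mathsf T}G)-\tr G\;\mathsf C(G,G)
=|e|^2\lambda^2(e\cdot\xi)-(e\cdot\xi)\lambda^2|e|^2=0.\qedhere
\]
\end{proof}

\section{Commutation and Null Forms}
\label{comm}

We shall use the Fourier transform in time, so it is convenient to switch off
the nonlinearity after a finite time. For $R\ge1$, let $\chi_R=\chi(t/R)$ and
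\[
\cN_R(U)=\chi_R^{-1}\cN(\chi_RU),
\]
which extends smoothly by zero to $\chi_R=0$. The equation
\begin{equation}
\label{trunc}
LU=\cN_R(U)
\end{equation}
agrees with \eqref{pde} for $t\le R$ and is linear for $t\ge2R$. It has the symmetrizer
$A^0(\chi_RU)$, and it preserves the condition $\Pi_0(D)U=0$.

By a \emph{null form} $Q(u,v)$ we mean either $B''(0)(u,v)$ or
$(u\cdot\nabla_UA^i)(0)\partial_iv$.

\begin{lemma}
\label{nd}
Let $U$ solve \eqref{trunc}, with $|U|_n$ small. The following hold uniformly in $R$.

{\rm (a)} For $|a|\le2n$,
\[
(\partial_t+A^i(\chi_RU)\partial_i)\Gamma^aU=O(|U|_n|U|_{2n}).
\]

{\rm (b)} If $\phi$ is a cutoff of scale $T$, then $\phi\cN_R(U)=F^{(2)}+F^{(3)}$.
For $|a|<2n$, the function $\Gamma^aF^{(2)}$ is a sum of terms
$\phi'Q(\Gamma^bU,\Gamma^cU)$, where $|b|+|c|\le|a|$ and $\phi'$ is a cutoff of scale $T$.
The remainder satisfies $|\Gamma^aF^{(3)}|\lesssim|U|_n|U|_{|a|+1}^2$.
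\end{lemma}

\begin{proof}
We have $L\partial=\partial L$ and $LS=(S+1)L$. For each $\Gamma$, the expression
$\Gamma Q(u,v)-Q(\Gamma u,v)-Q(u,\Gamma v)$ is a constant multiple of
$Q(u,v)$. Both statements now follow from the product and chain rules, with $F^{(2)}$ the quadratic part.
In each product at most $2n+1$ derivatives are shared, so at most one factor
carries more than $n$.
\end{proof}

We need a quantitative form of \eqref{nc} that remains valid where
eigenvalues meet. It comes from the \L ojasiewicz inequality
\cite[Section 2.6]{BCR}: if $\Psi_1,\Psi_2$ are continuous semialgebraic functions on a compact
semialgebraic set and $\Psi_1$ vanishes wherever $\Psi_2$ does, then
$|\Psi_1|\lesssim|\Psi_2|^\alpha$ for some $\alpha>0$.

\begin{lemma}
\label{null}
Given $c>0$, there is $\alpha>0$ such that, for $q=q_0,q_1$,
\[
|Z\cdot q(\zeta';Y,Y')|\lesssim\big(|P(\zeta)Y|+|P(\zeta)Y'|+|P(\zeta)Z|\big)^\alpha
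\]
whenever $|\zeta|=1$, $|\zeta_0|\ge c$, and $Y,Y',Z$ lie in the unit ball of
$\mathbb C^d$.
\end{lemma}

\begin{proof}
By \eqref{nc}, applied to real and imaginary parts, the left side vanishes
wherever the right side does.
\end{proof}

\section{Geometry of the Wave Surfaces}

By a \emph{phase} we mean a function
\[
\lambda(\eta)=\lambda_j(\eta)-\nu|\eta|,\qquad j\ne0,\quad|\nu|\le\nu_0 .
\]
Here $\nu_0$ is so small that $\lambda$ or $-\lambda$ satisfies the bounds in (H2). Then
$\nabla\lambda$ is a bi-Lipschitz map of $\mathbb S^2$ onto a convex surface. That
surface and the surface $\{|\lambda|=1\}$ have principal curvatures between two
positive constants. Given a phase and a unit vector $\zeta$, put
\[
\zeta_\lambda(\omega)=(-\lambda(\omega),\omega),\qquad
\vartheta(\omega)=\zeta_0+\zeta'\cdot\nabla\lambda(\omega),\qquad
\mu_\zeta(E)=\int_E\frac{d\omega}{|\vartheta(\omega)|+T^{-1}}.
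\]
Thus $\vartheta(\omega)$ is the rate at which a ray with wave normal $\omega$ crosses the
hyperplanes $X\cdot\zeta=\mbox{const}$.

\begin{lemma}
\label{slice}
The following hold for every phase.

{\rm (a)} $|\{\omega\in\mathbb S^2:|x\cdot\omega-t\lambda(\omega)|\le s\}|\lesssim s/t$ for
$s,t>0$.

{\rm (b)} $|\{\omega\in\mathbb S^2:|\vartheta(\omega)|\le s\}|\lesssim s$, and so
$\mu_\zeta(\mathbb S^2)\lesssim\ell$.

{\rm (c)} If $E$ lies in a cap of radius $r$ and
$|\zeta\wedge\zeta_\lambda(\omega)|\ge\varphi$ on $E$, then
$\mu_\zeta(E)\lesssim\ell r/\varphi$.
\end{lemma}

\begin{proof}
Consider a height function on a closed convex surface with pinched curvatures.
At a height differing by $z$ from the nearer of the two extreme values, the
level curve has length $O(z^{1/2})$, and the tangential gradient is
$\gtrsim z^{1/2}$. By the coarea formula, a slab of thickness $s$ cuts out an area
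$O(s)$.

For (a), write $x\cdot\omega-t\lambda=|\lambda|(x\cdot y\mp t)$, where
$y=\omega/|\lambda(\omega)|$, and apply this fact to $\{|\lambda|=1\}$. The result is the
bound $s/|x|$. If $|x|\ll t$, the set is empty unless $s\gtrsim t$. For (b), apply the
same fact to $\nabla\lambda(\mathbb S^2)$, noting that $|\vartheta|\gtrsim1$ if $|\zeta'|$ is
small.

For (c), Euler's identity gives
\[
\zeta=(\zeta'\cdot\omega)\,\zeta_\lambda(\omega)+O(|\vartheta|+|\zeta'\wedge\omega|).
\]
Hence $|\zeta'\wedge\omega|\gtrsim\varphi$ at the points of $E$ where
$|\vartheta|\ll\varphi$. The left side is the tangential gradient of $\vartheta$ on
$\nabla\lambda(\mathbb S^2)$. The level curves are plane and convex, so each has length
$O(r)$ in a ball of radius $O(r)$. Therefore
$|\{\omega\in E:|\vartheta|\le s\}|\lesssim sr/\varphi$ for $s\ll\varphi$. For larger $s$, the same bound
follows from $|E|\lesssim r$. Summing over dyadic $s$ gives (c).
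\end{proof}

The functions $\lambda_j$ are continuous roots of a polynomial, so they are
semialgebraic. Off the exceptional lines they are smooth, hence analytic \cite[Chapter 8]{BCR}, and
so they take distinct values on a dense open set. It follows that the
$\Pi_j$ are semialgebraic too. By the \L ojasiewicz inequality, at distance at least $r$ from the exceptional
directions on $\mathbb S^2$, where $r\le1$,
\begin{equation}
\label{sing}
\mbox{the derivatives of $\lambda_j$ and $\Pi_j$ of order $\le3$ are $O(r^{-C})$.}
\end{equation}

\begin{lemma}
\label{sa}
There is $\alpha>0$ such that the following sets are unions of $O(1)$ sets of
diameter $O(h^\alpha)$, uniformly in all parameters.

{\rm (a)} For $|j|\ne|k|$, any $l\ne0$, and any $\omega_*\in\mathbb S^2$, the set of
$\omega\in\mathbb S^2$ with
\[
|\zeta_{\lambda_l}(\omega_*)\cdot(1,\nabla\lambda_j(\omega))|
+\dist(\nabla\lambda_j(\omega),\Sigma_k)\le h.
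\]

{\rm (b)} For any two-dimensional subspace of $\rr^4$, the set of its unit vectors
with $|\zeta_0+\lambda_k(\zeta')|\le h$.
\end{lemma}

\begin{proof}
Each set has the form $\{y:\Psi(p,y)\le h\}$, where $\Psi\ge0$ is continuous and
semialgebraic on a product of compact semialgebraic sets. For each value of the parameter $p$, the
function $\Psi(p,\cdot)$ has finitely many zeros. In (a) this is (H3). In (b) it holds
because $\lambda_k$ is not linear on any plane sector.

By Hardt's triviality theorem \cite[Section 9.3]{BCR}, the connected components of these
sets are bounded in number and form a semialgebraic family. The supremum $\Delta(h)$ of
their diameters over all $p$ is thus a semialgebraic function. It tends to zero with $h$.
Otherwise, a Hausdorff limit of components would be a nontrivial connected set of zeros of
some $\Psi(p,\cdot)$. A semialgebraic function that tends to zero is $O(h^\alpha)$.
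\end{proof}

From now on, $\alpha\le1/2$ is an exponent valid in both Lemmas \ref{null} and \ref{sa}.

\section{Decay and Flux Inequalities}

An \emph{elementary wave} with phase $\lambda=\lambda_j-\nu|\cdot|$ and amplitude $f=\Pi_jf$ is
a function
\[
u[f](X)=\int e^{i(x\cdot\eta-t\lambda(\eta))}f(\eta)\,d\eta .
\]
We measure only the radial regularity of the amplitude:
\[
\nn f_k=\sup_\eta\;|\eta|^{5/4}\la\eta\ra^3\sum_{p+q\le k}|\eta|^p\,|(\eta\cdot\nabla)^qf(\eta)|.
\]
Since $Su[f]=-u[(\eta\cdot\nabla+3)f]$, each $\Gamma^au[f]$ is an elementary wave
whose amplitude $f_a$ satisfies $\nn{f_a}_k\lesssim\nn f_{k+|a|}$.

\begin{lemma}
\label{lin}
For $u=u[f]$ and $t>0$, we have $\|u(t)\|_{L^2}\lesssim\nn f_0$ and
\begin{gather}
\label{decay}
|u(t,x)|\lesssim t^{-1}\nn f_2,\\
\label{flux}
\|e^{-|t|/4T}u\|_\zeta^2\lesssim\int\frac{|f(\eta)|^2}{|\vartheta(\eta/|\eta|)|+T^{-1}}\,d\eta .
\end{gather}
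In particular, $\cX_T(u)\lesssim\ell^{1/2}\nn f_0$. If $f$ vanishes for
$\kappa\le|\eta|\le1/\kappa$, this last bound improves by the factor $\kappa^{1/4}$.
\end{lemma}

\begin{proof}
The $L^2$ bound is Plancherel's theorem. For \eqref{decay}, use polar coordinates and set
$s=x\cdot\omega-t\lambda(\omega)$. After two integrations by parts, the
part of the radial integral with $|\eta|\sim\rho$ is
$O(\rho^{7/4}\la\rho\ra^{-3}\la\rho s\ra^{-2}\nn f_2)$. The sum over dyadic $\rho$ is
$O(\la s\ra^{-7/4}\nn f_2)$. Integrate in $\omega$ using Lemma \ref{slice}(a).

For \eqref{flux}, the part of $f$ where $|\vartheta|\le1/T$ is handled by Plancherel's
theorem at each time. For the other part, restrict $u$ to a hyperplane
$X\cdot\zeta=y$. The frequency $\eta$ then appears at the point $p(\eta)$, the orthogonal projection of
$(-\lambda(\eta),\eta)$ onto $\zeta^\perp$. The map $p$ has Jacobian
$|\vartheta|$. By convexity it is at most two-to-one where $\vartheta\ne0$.
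Plancherel's theorem on the hyperplane bounds the integral of $|u|^2$ there by
$C\int|f|^2|\vartheta|^{-1}d\eta$.

The final statements follow from Lemma \ref{slice}(b).
\end{proof}

The next lemma shows that, for functions regular with respect to $S$, the Fourier transform
at $\Xi$ sees only a neighborhood of the hyperplane $X\cdot\Xi=0$.

\begin{lemma}
\label{slab}
If $S^kG\in L^1(\rr^4)$ for $k\le3$, then
\begin{equation}
\label{slab1}
|\widetilde G(\Xi)|\lesssim\sum_{k\le3}\int\la X\cdot\Xi\ra^{-3}|S^kG|\,dX .
\end{equation}
If $G$ is supported in $T\le t\le4T$ and $|G|_8\le v_1v_2$, then
\begin{equation}
\label{slab2}
w(\Xi)|\widetilde G(\Xi)|\lesssim\min(|\Xi|,|\Xi|^{-1})^{1/4}\,\cX_T(v_1)\cX_T(v_2).
\end{equation}
\end{lemma}

\begin{proof}
On functions of $s=X\cdot\Xi$, the field $S$ acts as $s\partial_s$. Hence
$e^{-is}=(1+is)^{-1}(1-S)e^{-is}$, and three integrations by parts give \eqref{slab1}.
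Summing over slabs, we also have
\begin{equation}
\label{slab3}
\|\la X\cdot\Xi\ra^{-1}v\|_{L^2(\rr^4)}^2\lesssim(1+|\Xi|^{-1})\|v\|_\zeta^2,\qquad\zeta=\Xi/|\Xi|.
\end{equation}
With the Cauchy--Schwarz inequality, this proves \eqref{slab2} for $|\Xi|\le1$. For $|\Xi|\ge1$, apply the same
argument to the fifth derivatives of $G$.
\end{proof}

\begin{lemma}
\label{conv}
Let $\lambda,\lambda'$ be phases, let $\kappa\le|\Xi|\le1/\kappa$, and put
\[
\Phi(\eta)=\tau+\lambda(\eta)+\lambda'(\xi-\eta).
\]
For measurable $E\subset\mathbb S^2$, let $\Omega_E$ be the set where $\eta/|\eta|\in E$ and both
$|\eta|$ and $|\xi-\eta|$ lie in $[\kappa,1/\kappa]$. Then
\[
\int_{\Omega_E}T\la T\Phi\ra^{-2}d\eta\lesssim\kappa^{-C}\ell^{1/2}\mu_\zeta(E)^{1/2},
\]
where $\mu_\zeta$ is formed with $\lambda$ and $\zeta=\Xi/|\Xi|$.
\end{lemma}

\begin{proof}
Let $\psi(\eta)=\chi(\kappa|\eta|)(1-\chi(2|\eta|/\kappa))$, which is nonnegative and equals 1 for
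$\kappa\le|\eta|\le1/\kappa$. Let $u$ and $u'$ be the scalar waves with phases $\lambda$, $\lambda'$ and
amplitudes $\mathbf 1_E(\eta/|\eta|)\psi$, $\psi$. The Fourier transform of $e^{-|t|/T}$ is
$2T\la T\tau\ra^{-2}$. So for $G=e^{-|t|/T}uu'$, the integral to be estimated is at most
$C\widetilde G(\Xi)$. Apply \eqref{slab1}, \eqref{slab3}, and \eqref{flux}, whose proof does not use the polarization.
The field $S$ differentiates amplitudes only radially, so it does not act on $\mathbf 1_E$.
\end{proof}

\section{Estimates for Null Forms}
\label{bil}

Inequality \eqref{slab2} bounds the interaction of two elementary waves by $\ell$.
We now gain a power of $T$, provided that one wave comes from a region much smaller than $T$ and that
the output is nearly characteristic. Let $\beta=1/100$ and
\[
\cC_{l,T}=\{\Xi:|\tau+\lambda_l(\xi)|\le T^{-\beta}|\Xi|\},
\]
with $\xi$ on the exceptional lines omitted.

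\begin{lemma}
\label{key}
There is $\gamma\in(0,1/8]$ such that the following holds for large $T$. Let $u$ be an
elementary wave with phase $\lambda_j$ and amplitude $f=\Pi_j\hat g$, where
\[
\nn f_9\le1,\qquad\sum_{p\le3}\|\la x\ra^2(x\cdot\nabla)^pg\|_{L^2}\le T^{5/4}.
\]
Let $u'$ be an elementary wave with phase $\lambda_k-\nu|\cdot|$ and amplitude $f'$, where
$|\nu|\lesssim T^{-\beta}$ and $\nn{f'}_9\le1$. Let $\phi$ be a cutoff of scale $T$, and let $G$ be
$\phi Q(u,u')$ or $\phi Q(u',u)$. Then
\[
w(\Xi)\,|\Pi_l(\xi)\widetilde G(\Xi)|\lesssim T^{-\gamma}\quad\mbox{for }\Xi\in\cC_{l,T}.
\]
\end{lemma}

\begin{proof}
Set $\zeta=\Xi/|\Xi|$, and form $\vartheta$ and $\mu_\zeta$ with the phase $\lambda_j$. We use the
scales
\[
h=T^{-\beta},\qquad\delta=h^{\alpha_1},\qquad r=\delta^\alpha,\qquad\varphi=r^{1/2},\qquad\kappa=T^{-\alpha_2}.
\]
The exponent $\alpha_1\le\alpha/4$ is fixed in Step 2. The exponent $\alpha_2$ is chosen last, much smaller
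than $\alpha\alpha_1\beta$. We write $a\lessapprox b$ for
$a\lesssim\kappa^{-C}\ell^Cb$, with $C$ independent of $\alpha_2$. It is enough to show that
each contribution is $\lessapprox$ a negative power of $T$ that does not depend on $\alpha_2$, or else
is $O(\ell\kappa^{1/4})$.

\smallskip
\emph{Step 1. Extreme frequencies.}
If $|\Xi|\notin[\kappa,1/\kappa]$, then \eqref{slab2} and Lemma \ref{lin} give the bound
$\ell\kappa^{1/4}$. They give the same bound for the parts of $f$ and $f'$ with
$|\eta|\lesssim\kappa$ or $|\eta|\gtrsim1/\kappa$. After inserting smooth radial cutoffs, we may
therefore assume that $|\Xi|$ lies in $[\kappa,1/\kappa]$, and that so does $|\eta|$ on the supports of both amplitudes.

\smallskip
\emph{Step 2. Rays that miss the hyperplane.}
Multiply $f$ by $1-\chi(\vartheta/h)$, and by a smooth angular cutoff that vanishes within
distance $r$ of the exceptional directions and equals 1 beyond distance $2r$. Call the product $f_0$.
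Since
\[
\zeta'\cdot\nabla_\eta(x\cdot\eta-t\lambda_j(\eta))=X\cdot\zeta-t\vartheta,
\]
integration by parts gives
\[
u[f_0]=t^{-1}\big\{(X\cdot\zeta)\,u[f_0/\vartheta]-i\,u[\zeta'\cdot\nabla(f_0/\vartheta)]\big\}.
\]
Use this identity twice, and then apply Plancherel's theorem, \eqref{sing}, and the hypothesis on $g$.
For $T\le t\le4T$ we obtain
\[
\|\la X\cdot\zeta\ra^{-2}u[f_0](t)\|_{L^2}\lessapprox T^{-2}h^{-4}r^{-C_1}T^{5/4},
\]
where $C_1$ depends only on the system. The same bound holds for $S^pu[f_0]$ and $\nabla S^pu[f_0]$ with
$p\le3$, because $S$ commutes with angular multipliers. Fix $\alpha_1$ so small that
$r^{-C_1}\le T^{1/10}$. In \eqref{slab1}, attach two powers of the weight to $u[f_0]$ and one
to $u'$. By \eqref{slab3} and Lemma \ref{lin}, the contribution of $f_0$ is
\[
\lessapprox T^{1/2}\,T^{-3/4}\,h^{-4}\,T^{1/10}\le T^{-1/10}.
\]

\smallskip
\emph{Step 3. Reduction to a resonance integral.}
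The amplitude $f-f_0$ is supported where $\omega=\eta/|\eta|$ either satisfies $|\vartheta(\omega)|\le2h$
or is within $2r$ of an exceptional direction. Let $Z$ be a unit vector in the range of $\Pi_l(\xi)$.
For $G=\phi Q(u,u')$, the contribution of $f-f_0$ to $Z\cdot\widetilde G(\Xi)$ is bounded by
\[
C\int T\la T\Phi\ra^{-2}\,\big|Z\cdot q\big(\xi-\eta;f(\eta),f'(\xi-\eta)\big)\big|\,d\eta,
\]
taken over this support. Here $q$ is the symbol of $Q$, and $\Phi$ is as in Lemma \ref{conv}.
For $Q(u',u)$ the symbol is $q(\eta;f',f)$ instead, which makes no difference below.
In either case the symbol is $\lessapprox1$.

The region $|\Phi|\ge h$ contributes $\lessapprox T^{-1}h^{-2}$. Elsewhere, the characteristic
frequencies
\[
\Xi_1=(-\lambda_j(\eta),\eta),\qquad\Xi_2=(-\lambda_k(\xi-\eta),\xi-\eta)
\]
satisfy
\begin{equation}
\label{res}
|\Xi-\Xi_1-\Xi_2|\lessapprox h .
\end{equation}
We divide what is left into three regions.

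\smallskip
\emph{Step 4. Parallel interactions.}
Suppose that $|\zeta\wedge\zeta_{\lambda_j}(\omega)|\le\varphi$. By \eqref{res}, each of
$\Xi_1$ and $\Xi_2$ is parallel to $\zeta$ up to an error $\lessapprox\varphi$. We have
$P(\Xi_1)f(\eta)=0$ and $P(\Xi_2)f'(\xi-\eta)=0$. Hence
\[
|P(\zeta)f(\eta)|+|P(\zeta)f'(\xi-\eta)|+|P(\zeta)Z|\lessapprox\varphi .
\]
Also $|\zeta_0|\gtrsim1$, because $\Xi\in\cC_{l,T}$. The first argument of $q$ is a multiple of
$\zeta'$ up to an error $\lessapprox\varphi$. By Lemma \ref{null}, the symbol is
$\lessapprox\varphi^\alpha$. By Lemma \ref{conv} with $E=\mathbb S^2$, so is the integral. This is the only place where the
null condition is used.

\smallskip
\emph{Step 5. Exceptional directions.}
From now on, $|\zeta\wedge\zeta_{\lambda_j}(\omega)|>\varphi$. Let $E$ consist of those $\omega$ that
are within $2r$ of an exceptional direction, together with, if $|k|\ne|j|$, those for which
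\[
|\vartheta(\omega)|\le2h\quad\mbox{and}\quad\dist(\nabla\lambda_j(\omega),\Sigma_k)\le\delta .
\]
The vector $\zeta$ is within $O(h)$ of a multiple of $\zeta_{\lambda_l}(\xi/|\xi|)$. So by Lemma
\ref{sa}(a), $E$ is covered by $O(1)$ caps of radius $O(r)$. Lemma \ref{slice}(c) gives
$\mu_\zeta(E)\lesssim\ell r/\varphi=\ell\varphi$. By Lemma \ref{conv}, this region contributes
$\lessapprox\varphi^{1/2}$.

\smallskip
\emph{Step 6. Transversal interactions.}
In the remaining region, $|\vartheta(\omega)|\le2h$ and $\omega\notin E$. We claim that
\begin{equation}
\label{grad}
|\nabla\Phi(\eta)|\ge\delta/2 .
\end{equation}
Indeed, $\nabla\Phi=\nabla\lambda_j(\eta)-\nabla\lambda_k(\xi-\eta)+O(h)$. For $|k|\ne|j|$, the
claim follows from the definition of $E$. For $k=\pm j$, failure of \eqref{grad} would force the direction of
$\xi-\eta$ to be $\pm\omega+O(\delta)$. Then $\Xi_2$ would be almost parallel to $\Xi_1$, and \eqref{res} would give
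$|\zeta\wedge\zeta_{\lambda_j}(\omega)|\lessapprox\delta$. This is impossible because $\delta\le\varphi^2$.

Since $\vartheta$ is Lipschitz, Lemma \ref{slice}(b) lets us cover the directions that occur in this region by
$O(1/h)$ caps of radius $h$, centered at such directions. Fix one cap, with center $\omega_0$, and let
$\eta=\rho\omega$ be a point of the region with $\omega$ in that cap. By \eqref{res}, the vector
\[
\Xi(\rho)=\Xi-\rho\,\zeta_{\lambda_j}(\omega_0)
\]
is at distance $\lessapprox h$ from $\Xi_2$. It lies in a fixed two-dimensional subspace. By Lemma
\ref{sa}(b), its direction belongs to one of $O(1)$ arcs of length $\lessapprox h^\alpha$. As $\rho$ varies, this direction
turns monotonically through less than a half circle, with speed
\[
|\Xi\wedge\zeta_{\lambda_j}(\omega_0)|\,/\,|\Xi(\rho)|^2\gtrsim\kappa^3\varphi .
\]
So $\rho$ is confined to $O(1)$ intervals of length $\lessapprox h^\alpha/\varphi$.

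The region is thus covered by $O(1/h)$ boxes with sides $\lessapprox h,\ h,\ h^\alpha/\varphi$. On each
box, $\nabla\Phi$ varies by $\lessapprox h^\alpha/\varphi$, which is much less than $\delta$ because $\alpha_1\le\alpha/4$.
By \eqref{grad}, the derivative of $\Phi$ in some fixed direction is $\gtrsim\delta$ throughout the box.
Integrate first in that direction. The projection of the box has area
$\lessapprox h^{1+\alpha}/\varphi$, so the total contribution is
\[
\lessapprox h^{-1}\,\delta^{-1}\,h^{1+\alpha}\varphi^{-1}\le h^{\alpha/2}.\qedhere
\]
\end{proof}

\section{Energy Estimates}
\label{energy}

\subsection*{The bootstrap}
We now prove Theorem \ref{thm}. Let $\gamma$ be the exponent of Lemma \ref{key}, and fix an
integer $n\ge16+400/\gamma$. Let $U$ be a solution of \eqref{trunc} with the given data, defined for all
$t\ge0$. Put $\psi_T(t)=\chi(t/2T)-\chi(t/T)$ for $t\ge0$, and define
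\[
F_1=\psi_1\cN_R(U)-\chi'(t)U,\qquad F_T=\psi_T\cN_R(U)\quad(T\ge2).
\]
Each $F_T$ is supported in $T\le t\le4T$, and $\Pi_0(D)F_T=0$. Since $L((1-\chi(t))U)=\sum F_T$, we have
\begin{equation}
\label{duh}
U(t)=\sum_T\int_0^te^{-i(t-s)A(D)}F_T(s)\,ds\qquad(t\ge2).
\end{equation}
Define
\[
M_k(T)=\max_{|a|\le k}\ \max_{j\ne0}\ \sup_{\Xi\in\cC_{j,T}}
w(\Xi)\,\big|\Pi_j(\xi)\widetilde{\Gamma^aF_T}(\Xi)\big| .
\]
Let $\eps_1=K\eps$, with $K$ a large constant, and assume that
\begin{gather}
\label{b1}
|U(t,x)|_n\le\eps_1\la t\ra^{-1}\quad\mbox{for }0\le t\le4R,\\
\label{b2}
M_n(T)\le\eps_1T^{-\gamma}\quad\mbox{for all }T.
\end{gather}
We shall recover both bounds with $C\eps$ in place of $\eps_1$, where $C$ is independent of $K$ and
$R$. We take $\eps$ so small that $\eps_1^2\le\eps$.

\subsection*{Higher energy}
Apply the energy identity, with the symmetrizer $A^0(\chi_RU)$ and the weight $\la x\ra^{2k}$, to the
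equations of Lemma \ref{nd}(a). For $E_k=\|\la x\ra^k|U|_{2n}\|_{L^2}$, $k=0,1,2$, or rather for the equivalent
symmetrized norms, \eqref{b1} gives
\[
E_k'\lesssim\eps_1\la t\ra^{-1}E_k+kE_{k-1}.
\]
It follows that
\begin{equation}
\label{top}
E_k(t)\lesssim\eps\la t\ra^{k+C\eps_1},\qquad k=0,1,2.
\end{equation}
Put $\sigma=10^{-3}$, and assume that $C\eps_1\le\sigma$. For $|a|<2n$ and $k\le2$, we deduce that
\begin{equation}
\label{src}
\|\la x\ra^k\Gamma^aF_T(t)\|_{L^2}\lesssim\eps T^{k-1+\sigma},\qquad
\|\Gamma^aF_T(t)\|_{L^1}\lesssim\eps T^{2\sigma}.
\end{equation}
For $|a|\le n$, the only term in $\Gamma^aF_T$ with $n+1$ derivatives on one factor is the
quasilinear one. Writing it as a divergence plus lower order terms, we get from \eqref{b1}
\begin{equation}
\label{src2}
\Gamma^aF_T=G_0+\partial_iG_i,\qquad|G_0|+|G_i|\lesssim\eps T^{-2}\qquad(|a|\le n,\ T\ge2).
\end{equation}

\subsection*{Splitting the solution}
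The next lemma separates what was produced early, what was produced late, and a
noncharacteristic remainder.

\begin{lemma}
\label{split}
Assume \eqref{src} and \eqref{src2}. Suppose that $M_n(T)\le\eps_2T^{-\gamma}$ for all $T$, where $\eps_2\ge\eps$.
Then for large $T$ and $T\le t\le4T$, we have $U=U^e+U^l+U^f$ with the following properties.

{\rm (a)} $U^e$ is the sum over $j$ of elementary waves with phases $\lambda_j$ and amplitudes
$\Pi_j\hat g$, and $\nn{\Pi_j\hat g}_{n+9}\lesssim\eps_2$. For $|b|\le n$, the amplitudes of $\Gamma^bU^e$ are
$\Pi_j\hat g_b$, where
\[
\sum_{p\le3}\|\la x\ra^2(x\cdot\nabla)^pg_b\|_{L^2}\lesssim\eps T^{5/4}.
\]

{\rm (b)} $U^l$ is a superposition of elementary waves with $|\nu|\lesssim T^{-\beta}$. The total of their
norms $\nn{\cdot}_{n+9}$ is $O(\eps_2T^{-0.57\gamma})$.

{\rm (c)} The remainder satisfies
\[
|U^f|_n\lesssim\eps T^{-5/4},\qquad\cX_T(|U^f|_{n+9})\lesssim\eps T^{-1/7},\qquad
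\|U^f(t)\|_{L^2}\lesssim\eps T^{-1/4}.
\]
\end{lemma}

\begin{proof}
We first gain ten derivatives by interpolation. On the Fourier side, a translation field is multiplication by a component of
$i\Xi$, and $S$ is $-\Xi\cdot\nabla-4$. The set $\cC_{j,T}$ is conic, and $\Pi_j$ is constant along rays. The
interpolation inequality for sup norms of derivatives on an interval, applied along rays, therefore gives
\[
M_{k+1}\lesssim M_k^{1-1/p}M_{k+p}^{1/p}.
\]
By \eqref{src}, $M_{2n-6}(T)\lesssim\eps T^{1+2\sigma}$. Take $p=n-16$. Each step from $k=n$ to
$k=n+10$ loses at most $T^{2/p}$, and $20/p\le\gamma/20$. Thus
\begin{equation}
\label{interp}
M_{n+10}(T)\lesssim\eps_2T^{-0.95\gamma}.
\end{equation}

Now let $T\le t\le4T$. For $T'\le T/4$, the term of \eqref{duh} containing $F_{T'}$ is a free wave. Up to
a constant, it is the sum of the elementary waves with amplitudes
\begin{equation}
\label{amp}
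\Pi_j(\eta)\widetilde{F_{T'}}(-\lambda_j(\eta),\eta).
\end{equation}
By \eqref{interp}, their norms are $O(\eps_2T'^{-0.95\gamma})$. We put the terms with $T'\le T^{3/5}$ into $U^e$ and the
others into $U^l$.

The functions $(x\cdot\nabla)^pg_b$ are combinations of the integrals
$\int e^{isA(D)}\Gamma^aF_{T'}(s)\,ds$ with $|a|\le n+3$. Since
$|\nabla_\eta^ke^{isA(\eta)}|\lesssim s^k$, the bound \eqref{src} shows that such an integral has norm
$O(\eps T'^{2+\sigma})$ with the weight $\la x\ra^2$. Summation over $T'\le T^{3/5}$ completes the proof of (a).

There remain the terms with $T'=T/2,\,T,\,2T$. In these we may insert the factor $\chi((t-s)/4T)$ into
\eqref{duh}. The term is then obtained from $F_{T'}$ by the space-time multiplier $m_T(P(\Xi))$, where
\[
m_T(z)=\int_0^\infty e^{-isz}\chi(s/4T)\,ds,\qquad|\partial_z^km_T(z)|\lesssim(|z|+T^{-1})^{-1-k}.
\]
Let $h=T'^{-\beta}$, and split $m_T(z)$ by the cutoff $\chi(2z/h|\Xi|)$.

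In the part containing the cutoff, the $\Pi_j$-component is supported in $\cC_{j,T'}$. Change variables by
$\Xi=(-\lambda_j(\eta)+\nu|\eta|,\eta)$. This exhibits that part as an integral, over
$|\nu|\lesssim T^{-\beta}$, of elementary waves with amplitudes
\[
c\,|\eta|\,m_T(\nu|\eta|)\,\chi\big(2\nu|\eta|/h|\Xi|\big)\,\Pi_j(\eta)\widetilde{F_{T'}}(\Xi).
\]
The cutoff is constant along rays, and
\[
|\eta|\,(|\nu||\eta|+T^{-1})^{-1}\le\la\eta\ra(|\nu|+T^{-1})^{-1}.
\]
So the norm $\nn{\cdot}_{n+9}$ of this amplitude is $O((|\nu|+T^{-1})^{-1}M_{n+10}(T'))$. Its integral in $\nu$ is
$O(\eps_2\ell T^{-0.95\gamma})$. Adding these waves to $U^l$, we obtain (b).

The other part defines $U^f$. Its multiplier is $\theta(\Xi,P(\Xi))$, where
\[
\theta(\Xi,z)=m_T(z)\big(1-\chi(2z/h|\Xi|)\big).
\]
On $|\Xi|\sim\rho$ it has size $O(h^{-1}\rho^{-1})$. It is also smooth there, although the $\Pi_j$ need not be. To
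quantify this, rescale to $\rho=1$, cut $\theta$ off for large $z$, write it as a Fourier integral in $z$, and substitute
the symmetric matrix $P(\Xi)$. Three derivatives of the multiplier are then controlled by five derivatives of $\theta$.
Hence the dyadic piece at frequency $\rho$ has a kernel with norm $O(h^{-6}\rho^{-1})$ in $L^1(\rr^4)$.
Commutation with $S$ applies $\Xi\cdot\nabla$ to the multiplier, which preserves these bounds.

Let $G_\rho$ be the part of $G=\Gamma^aF_{T'}$ at space-time frequency $\rho$. By \eqref{src}, \eqref{src2}, and the
inequalities of Bernstein and Sobolev,
\begin{align*}
\|G_\rho\|_{L^\infty}&\lesssim\eps\min\big(\rho^3T^{2\sigma},\la\rho\ra T^{-2},\rho^{-1}\big),&&|a|\le n,\\
\|G_\rho\|_{L^\infty_tL^2_x}+T^{-1/2}\|G_\rho\|_{L^2(\rr^4)}&\lesssim\eps T^{2\sigma}\min\big(\rho^{3/2},T^{-1}\big),&&|a|\le n+9.
\end{align*}
Moreover, a function $v$ with frequencies of size $\rho$ satisfies
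$\|v\|_\zeta\lesssim\min(1,\rho^{1/2})\|v\|_{L^2(\rr^4)}$, by Bernstein's inequality in the direction $\zeta$. Now sum over
dyadic $\rho$, using the kernel bound for the first and third quantities in (c) and Plancherel's theorem for the second.
The main contributions come from $\rho$ near $T^{-2/3}$, and we obtain the respective bounds
\[
\eps h^{-6}T^{-4/3+2\sigma},\qquad\eps h^{-1}T^{-1/6+2\sigma},\qquad\eps h^{-6}T^{-1/3+2\sigma}.
\]
These imply (c).
\end{proof}

\subsection*{Bound for the amplitudes}
We next improve \eqref{b2}. For bounded $T$, \eqref{src} already gives $M_n(T)\lesssim\eps$. For large
$T$, apply Lemma \ref{split} with $\eps_2=\eps_1$. By Lemma \ref{lin},
\[
\cX_T(|U|_{n+9})+\cX_T(|U^e|_{n+9})\lesssim\eps_1\ell^{1/2},\qquad
\cX_T(|U^l|_{n+9})\lesssim\eps_1\ell^{1/2}T^{-0.57\gamma}.
\]
Expand $\Gamma^aF_T$, $|a|\le n$, by Lemma \ref{nd}(b), and insert the splitting into each term
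$\phi'Q(\Gamma^bU,\Gamma^cU)$. There are four kinds of contributions to $M_n(T)$.

\begin{enumerate}
\item The cubic remainder contributes $O(\eps_1^3\ell T^{-1})$, by \eqref{slab2} and \eqref{b1}.
\item Terms with a factor $U^f$ contribute $O(\eps_1^2\ell^{1/2}T^{-1/7})$, by \eqref{slab2}.
\item Terms with two factors $U^l$ contribute $O(\eps_1^2\ell T^{-1.14\gamma})$, by \eqref{slab2}.
\item In every other term, one factor comes from $U^e$ and the other is a superposition of elementary waves. By
Lemma \ref{key}, these contribute $O(\eps_1^2T^{-\gamma})$.
\end{enumerate}
Since $\gamma\le1/8$ and $\eps_1^2\le\eps$, we conclude that
\begin{equation}
\label{b2new}
M_n(T)\le C\eps T^{-\gamma}\quad\mbox{for all }T.
\end{equation}

\subsection*{Conclusion of the proof}
By \eqref{b2new}, Lemma \ref{split} now applies with $\eps_2=C\eps$. Use \eqref{decay} for $U^e$ and $U^l$,
and part (c) of the lemma for $U^f$. This gives $|U|_n\le C\eps/t$ for large $t$. For bounded $t$,
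the same bound follows from \eqref{top} and Sobolev's inequality. Fixing $K$ large, we have shown that
\eqref{b1} and \eqref{b2} imply the same inequalities with $\eps_1/2$.

We conclude by continuity in $R$. The equation \eqref{trunc} is nonlinear only for $t\le2R$, so the local
theory of symmetric hyperbolic systems \cite{Ka} applies on a compact time interval. For $R=1$ it gives a
solution satisfying \eqref{b1} and \eqref{b2}. Consider the set of $R\ge1$ for which such a solution exists.
It is closed, by the uniform bound \eqref{top}. It is also open in $[1,\infty)$. Indeed, the solution depends continuously on $R$
in the weighted norms of order less than $2n$, only finitely many $F_T$ are nonzero, and these norms control the
quantities in \eqref{b1} and \eqref{b2}. So every $R\ge1$ belongs to the set.

The solution of \eqref{trunc} solves \eqref{pde} for $t\le R$. By local uniqueness, letting $R\to\infty$ yields
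the global solution, and \eqref{b1} and \eqref{top} are the stated bounds.

Finally, let $U_+$ be the sum over all $T'$ of the free waves with amplitudes \eqref{amp}, formed with the global
solution. By \eqref{b2new} the sum converges in $L^2$, and the terms with $T'>T^{3/5}$ total
$O(\eps T^{-3\gamma/5})$. The other terms make up $U^e$. Parts (b) and (c) of Lemma \ref{split}, used with $R\ge8T$, then give
$\|U(t)-U_+(t)\|_{L^2}\lesssim\eps T^{-\gamma/2}$ for $T\le t\le4T$. Theorem \ref{thm} is proved. \qed

\begin{thebibliography}{99}

\bibitem{Ag} R. Agemi, \emph{Global existence of nonlinear elastic waves},
Invent. Math. \textbf{142} (2000), 225--250.

\bibitem{AL} V. I. Alshits and J. Lothe, \emph{Elastic waves in triclinic crystals. I},
Sov. Phys. Crystallogr. \textbf{24} (1979).

\bibitem{An} J. Anderson, \emph{Global stability for a nonlinear system of anisotropic wave
equations}, arXiv:2104.11001.

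\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{Ch} D. Christodoulou, \emph{Global solutions of nonlinear hyperbolic equations for small
initial data}, Comm. Pure Appl. Math. \textbf{39} (1986), 267--282.

\bibitem{GMS} P. Germain, N. Masmoudi, and J. Shatah, \emph{Global solutions for 3D quadratic
Schr\"odinger equations}, Int. Math. Res. Not. (2009), 414--432.

\bibitem{J1} F. John, \emph{Plane Waves and Spherical Means Applied to Partial Differential
Equations}, Interscience, 1955.

\bibitem{J2} F. John, \emph{Formation of singularities in elastic waves}, Lecture Notes in Phys.
\textbf{195}, Springer, 1984, 194--210.

\bibitem{J3} F. John, \emph{Almost global existence of elastic waves of finite amplitude arising from
small initial disturbances}, Comm. Pure Appl. Math. \textbf{41} (1988), 615--666.

\bibitem{Ka} T. Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems},
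Arch. Rational Mech. Anal. \textbf{58} (1975), 181--205.

\bibitem{Kl} S. Klainerman, \emph{The null condition and global existence to nonlinear wave
equations}, Lectures in Appl. Math. \textbf{23}, Amer. Math. Soc., 1986, 293--326.

\bibitem{KM} S. Klainerman and M. Machedon, \emph{Space-time estimates for null forms and the local
existence theorem}, Comm. Pure Appl. Math. \textbf{46} (1993), 1221--1268.

\bibitem{KS} S. Klainerman and T. C. Sideris, \emph{On almost global existence for nonrelativistic
wave equations in 3D}, Comm. Pure Appl. Math. \textbf{49} (1996), 307--321.

\bibitem{KW} S. Klainerman and X. Wang, \emph{Decay estimates of wave equations in un-isotropic
media}, arXiv:2508.12049.

\bibitem{Li2} O. Liess, \emph{Global existence for the nonlinear equations of crystal optics},
Journ\'ees \'Equations aux D\'eriv\'ees Partielles (1989).

\bibitem{Li} O. Liess, \emph{Decay estimates for the solutions of the system of crystal optics},
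Asymptotic Anal. \textbf{4} (1991), 61--95.

\bibitem{PS} F. Pusateri and J. Shatah, \emph{Space-time resonances and the null condition for
first-order systems of wave equations}, Comm. Pure Appl. Math. \textbf{66} (2013), 1495--1540.

\bibitem{S1} T. C. Sideris, \emph{The null condition and global existence of nonlinear elastic
waves}, Invent. Math. \textbf{123} (1996), 323--342.

\bibitem{S2} T. C. Sideris, \emph{Nonresonance and global existence of prestressed nonlinear elastic
waves}, Ann. of Math. \textbf{151} (2000), 849--874.

\bibitem{ST} T. C. Sideris and S.-Y. Tu, \emph{Global existence for systems of nonlinear wave
equations in 3D with multiple speeds}, SIAM J. Math. Anal. \textbf{33} (2001), 477--488.

\bibitem{Sto} M. Stoth, \emph{Decay estimates for solutions of linear elasticity for anisotropic
media}, Math. Methods Appl. Sci. \textbf{19} (1996), 15--31.

\bibitem{W} X. Wang, \emph{Global solution of 3D anisotropic wave equations with the same speed in
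one direction}, arXiv:2303.03973.

\bibitem{Yo} K. Yokoyama, \emph{Global existence of classical solutions to systems of wave equations
with critical nonlinearity in three space dimensions}, J. Math. Soc. Japan \textbf{52} (2000),
609--632.

\end{thebibliography}

\end{document}
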